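\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Stationary Navier-Stokes equations in every dimension]{Regular solutions of the stationary Navier-Stokes equations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Boch}{\overrightarrow{\Delta}}

\begin{document}

\begin{abstract}
We prove that the stationary Navier-Stokes equations with a force of arbitrary size have a regular solution in every dimension. This holds on the Euclidean space, on every closed Riemannian manifold, and on a class of non-compact manifolds containing the hyperbolic spaces. On $\R^n$ and on the flat torus it was known for $n\leq 15$.

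The proof combines a scalar inequality, given by Bochner's identity, with a Hardy inequality for the velocity.

We also remove the restriction $n\le 16$ from the existence theory of self-similar stationary solutions.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the steady motion of a viscous incompressible fluid driven by a given force, in a space of large dimension. We begin with what is known in the flat case. On $\R^n$ or on the torus $\mathbb{T}^n$, the velocity $u$ and the pressure $p$ solve
\begin{equation}\label{flat}
\left\{\begin{array}{l} -\Delta u+(u\cdot\nabla)u+\grad p=f,\\ \dive u=0,\end{array}\right.
\end{equation}
where the viscosity has been set equal to $1$. If $u$ is a solution, so is $\lambda u(\lambda x)$, with the force $\lambda^3f(\lambda x)$. The critical Lebesgue spaces are thus $L^n$ for the velocity and $L^{n/3}$ for the force.

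The method of Leray \cite{Leray} gives a weak solution with $\nabla u\in L^2$ in any dimension. When $f$ is smooth, such a solution is smooth if $n\leq3$ (see \cite{Galdi}) and if $n=4$ (see \cite{Gerhardt}). For $n\geq5$ the energy is supercritical. For $n=5$ it has the same scaling as the energy of the three-dimensional evolution problem, and there is a similar partial regularity theory \cite{Struwe88}. One is led to the following question: \emph{does \eqref{flat} have a regular solution for every smooth, compactly supported force (of mean zero on the torus), whatever its size and whatever the dimension?}

The first answers date from the nineties. Struwe \cite{Struwe95} treated $\R^5$ and $\mathbb{T}^5$. Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR94,FR95,FR95b} treated $\mathbb{T}^n$ for $5\leq n\leq15$, and they obtained interior regularity for the Dirichlet problem when $n=5,6$ \cite{FR94b,FR96}. Li and Yang \cite{LiYang} reached $n\leq15$ on $\R^n$, for bounded forces with compact support. For locally Lipschitz forces homogeneous of degree $-3$, Bang, Gui, Liu, Wang and Xie \cite{BGLWX} constructed self-similar solutions when $4\leq n\leq16$. To our knowledge, the question has remained open for general forces above these dimensions.

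All these works rely on the head pressure $\theta=\frac12|u|^2+p$, which is a subsolution of a scalar equation with source $f\cdot u-\dive f$ (see also \cite{GW}). A bound for $\theta_+$ in $L^m$ with $m>n/2$ implies regularity. To obtain it from a Lebesgue norm of the source, one needs $u\in L^t$ with $t>n/4$. The available estimates give $t<4$, whence the condition $n<16$.

We shall answer the question affirmatively in every dimension (Theorem \ref{main}). For $n\geq6$ the force may have any subcritical integrability $q>n/3$. The space may be $\R^n$, any closed manifold, or a non-compact manifold such as the hyperbolic space.

Our argument has points in common with the one which Pierfelice \cite{Pierfelice} used for the evolution problem on non-compact manifolds. There, Bochner's identity turns an equation for a vector field into an inequality for a scalar function, the scalar problem is estimated by testing with powers of the unknown, and the pressure is singled out as the Lebesgue solution of its elliptic equation. In \cite{Pierfelice} this reduction is applied to the linear part of the system, and the convection is a perturbation. Here a similar reduction is applied to the full system, so that the scalar function is $\theta$ instead of $|u|$, and the convection drops out of the estimates. The new ingredient is the Hardy inequality
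\begin{equation}\label{hardyintro}
\int|u|^2w^2\leq C_\varepsilon\big(1+\|\theta_+\|_{L^m}\big)^{1+\varepsilon}\,\|w\|^2_{H^1},
\end{equation}
written here on a closed manifold for solutions of bounded energy. It replaces the Lebesgue norms of $u$. Since the exponent $1+\varepsilon$ does not depend on $n$, the scalar estimate closes in all dimensions.

The paper is organized in the following way. Section \ref{secgeo} describes the manifolds and lists the classical tools that we use. In Section \ref{seceq} we write the equations on a manifold and derive two identities for the head pressure. Section \ref{secloc} contains the local theory, namely the inequality \eqref{hardyintro} and a regularity estimate. The existence theorems are proved in Section \ref{secex}, first for solutions of finite energy and then for self-similar solutions. In Section \ref{secrem} we indicate what is left open.

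\section{Geometric and analytic background}\label{secgeo}

\subsection{Operators on vector fields}
Let $(M,g)$ be a smooth, complete, connected Riemannian manifold without boundary, of dimension $n\geq5$. We write $\nabla$ for the Levi-Civita connection, $R$ for the curvature tensor, $\Delta_g$ for the Laplace-Beltrami operator and $\Boch=-\nabla^*\nabla$ for the Bochner Laplacian. The Ricci operator $r$ is defined by $g(r(u),v)=\Ric(u,v)$. We set $2^*=2n/(n-2)$ and $t_\pm=\max(\pm t,0)$.

A vector field $u$ satisfies Bochner's identity and Kato's inequality
\begin{equation}\label{bochner}
\tfrac12\Delta_g|u|^2=g(\Boch u,u)+|\nabla u|^2,\qquad |\nabla|u||\leq|\nabla u|.
\end{equation}
Its vorticity is the $2$-form $\omega=du^\flat$, and $|\omega|^2=|\nabla u|^2-\nabla_iu^j\nabla_ju^i$. When $\dive u=0$, commuting derivatives gives
\begin{equation}\label{comm}
\dive\Boch u=\dive r(u),\qquad \dive\nabla_uu=\nabla_iu^j\nabla_ju^i+\Ric(u,u).
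\end{equation}

\subsection{The manifolds}
We always assume that one of the following holds:
\begin{itemize}
\item {\bf (E)} $M$ is the Euclidean space $\R^n$;
\item {\bf (C)} $M$ is closed;
\item {\bf (N)} $M$ is non-compact, $|R|+|\nabla R|+|\nabla^2R|$ is bounded, the injectivity radius is positive, $\Ric\leq0$, and $\|\varphi\|_{L^2}\leq C\|\nabla\varphi\|_{L^2}$ for all $\varphi\in H^1(M)$.
\end{itemize}
By \cite{Setti}, the class {\bf (N)} contains the manifolds of \cite{Pierfelice}, and in particular the symmetric spaces of non-compact type.

Multiplying $g$ by a large constant does not affect our problem, see \eqref{scaling}. We may therefore assume that the injectivity radius exceeds $10$, and that every ball of radius $10$ has coordinates in which $\frac12\delta_{ij}\leq g_{ij}\leq2\delta_{ij}$ and the $g_{ij}$ are bounded in $C^3$, uniformly in the ball (see \cite{Hebey}). The same then holds for the metrics $\rho^{-2}g$, uniformly in $0<\rho\leq1$. Moreover, $M$ is covered by unit balls whose doubles have bounded overlap, and $H^1(M)\subset L^{2^*}(M)$.

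Let $\mathcal E$ be the space of $H^1$ vector fields in the cases {\bf (C)} and {\bf (N)}. In the case {\bf (E)}, let it be the space of $u\in L^{2^*}$ with $\nabla u\in L^2$. Let $\mathcal V\subset\mathcal E$ consist of the divergence free fields, which in the case {\bf (C)} are also required to be $L^2$-orthogonal to the Killing fields. We put
$$a(u,v)=\int_Mg(\nabla u,\nabla v)-\Ric(u,v).$$

\begin{remark}\label{rem}
Two global facts will be used.
\begin{enumerate}
\item The form $a$ is coercive on $\mathcal V$. This is clear in the case {\bf (E)}. In the case {\bf (N)} it follows from $\Ric\leq0$, Kato's inequality and the Poincar\'e inequality for $|u|$. In the case {\bf (C)} it follows from Rellich's theorem, since $a(u,v)=\frac12\int g(\nabla u+\nabla u^t,\nabla v+\nabla v^t)$ when $\dive u=0$.
\item Let $2\leq t<\infty$ and $\varphi\in L^2\cap L^t$, of mean zero in the case {\bf (C)}. Then $Y_\varphi=\grad\Delta_g^{-1}\varphi$ satisfies
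\begin{equation}\label{Yphi}
\dive Y_\varphi=\varphi,\qquad\|Y_\varphi\|_{\mathcal E}\leq C\|\varphi\|_{L^2},\qquad\|\nabla Y_\varphi\|_{L^t}\leq C_t\|\varphi\|_{L^t}.
\end{equation}
This is the Calder\'on-Zygmund inequality in the cases {\bf (E)} and {\bf (C)}. In the case {\bf (N)}, the heat semigroup decays exponentially on $L^t$, so that $\Delta_g^{-1}$ is bounded on $L^t$, and one adds up the local Calder\'on-Zygmund inequalities.
\end{enumerate}
\end{remark}

\subsection{Local inequalities}\label{secell}
Unless otherwise stated, the exponents $q$ and $m$ satisfy
\begin{equation}\label{qm}
\max\Big(2,\frac n3\Big)<q<n,\qquad m=\frac{nq}{n-q}.
\end{equation}
Thus $m>n/2>2$, and on a ball $W^{1,m}$ is compactly embedded in $L^{2m}$. We write $B_\rho=B(x_0,\rho)$ for balls with a common center, on which no constant will depend.

We need three standard consequences of interior elliptic theory (see \cite{Galdi} for the flat case). First, if $\dive u=0$, then
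\begin{equation}\label{divcurl}
\|\nabla u\|_{L^{4/3}(B_{1/2})}\leq C\big(\|\omega\|_{L^{4/3}(B_{3/4})}+\|u\|_{L^{4/3}(B_{3/4})}\big).
\end{equation}
Second, if $-\Boch v-r(v)+\grad p=f-\dive T$ and $\dive v=0$, then
\begin{multline}\label{stokes}
\|v\|_{W^{1,m}(B_1)}+\|p\|_{L^m(B_1)}\\ \leq C\big(\|T\|_{L^m(B_2)}+\|f\|_{L^q(B_2)}+\|v\|_{L^1(B_2)}+\|p\|_{L^1(B_2)}\big).
\end{multline}
Third, suppose in addition that $T=v\otimes v$, with $v\in W^{1,m}_{loc}$ and $p\in L^m_{loc}$. Since $2m>n$, the nonlinearity is subcritical. Hence $f\in L^t_{loc}$ with $q\leq t<\infty$ implies $v\in W^{2,t}_{loc}$ and $p\in W^{1,t}_{loc}$. The resulting local bounds depend only on the local norms just listed, and tend to zero with them. Moreover $(v,p)$ is smooth on any open set where $f$ is smooth. We refer to this third fact as \emph{the bootstrap}.

Finally, we shall use the following theorem, see \cite{Fefferman,CF}.

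\begin{lemma}[Fefferman-Phong inequality]\label{FP}
Let $1<b\leq n/2$, and let $V\geq0$ be a function on $\R^n$ such that
$$\rho^2\Big(\rho^{-n}\int_{B(x,\rho)}V^b\Big)^{1/b}\leq\Lambda\qquad\text{for all }x\in\R^n,\ \rho>0.$$
Then $\int Vw^2\leq C(n,b)\,\Lambda\int|\nabla w|^2$ for all $w\in H^1(\R^n)$.
\end{lemma}

\section{The stationary equations on manifolds}\label{seceq}

With the viscosity operator of \cite{EbinMarsden}, which is the one used in \cite{Pierfelice}, the system \eqref{flat} becomes
\begin{equation}\label{NS}
\left\{\begin{array}{l}-\Boch u-r(u)+\nabla_uu+\grad p=f,\\ \dive u=0.\end{array}\right.
\end{equation}
It is invariant under the change of scale
\begin{equation}\label{scaling}
(g,u,p,f)\longmapsto(\rho^{-2}g,\ \rho^2u,\ \rho^2p,\ \rho^4f),
\end{equation}
which turns balls of radius $\rho$ into unit balls and multiplies $|u|$, $p$, $|f|$ by $\rho$, $\rho^2$, $\rho^3$ respectively. Throughout the paper we set
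$$\theta=\tfrac12|u|^2+p,\qquad h=f+2r(u).$$
Let $(u,p)$ be a smooth solution. By \eqref{comm}, the pressure solves
\begin{equation}\label{press}
\Delta_gp=\dive h-\dive\nabla_uu.
\end{equation}

\begin{lemma}
The head pressure satisfies
\begin{equation}\label{head}
-\Delta_g\theta+\nabla_u\theta+|\omega|^2=g(h,u)-\dive h.
\end{equation}
\end{lemma}
\begin{proof}
Bochner's identity and \eqref{NS} give
\begin{equation}\label{locen}
\tfrac12\Delta_g|u|^2=\nabla_u\theta-\Ric(u,u)-g(f,u)+|\nabla u|^2.
\end{equation}
We add \eqref{press} and use the second formula in \eqref{comm}.
\end{proof}

The second identity comes from testing \eqref{press} with radial functions, as in \cite{FR94,Struwe95}. Fix $x\in M$, let $s$ be the distance to $x$, and let $Y=\phi(s)\,s\grad s$, where $\phi(s)$ is smooth on $M$ and compactly supported within the injectivity radius. The field $Y$ is the gradient of a compactly supported function, so that \eqref{press} yields
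\begin{equation}\label{virial}
\int_Mp\dive Y+g(\nabla_uY,u)=-\int_Mg(h,Y).
\end{equation}
Since $\nabla^2(s^2/2)=g+O(s^2)$ for $s\leq2$, the integrand on the left equals there
\begin{multline}\label{integrand}
(n\phi+s\phi')\,\theta-\tfrac12\big((n-2)\phi+s\phi'\big)|u|^2+s\phi'\,g(u,\grad s)^2\\+O(s^2|\phi|)\big(|u|^2+|\theta|\big).
\end{multline}
On $\R^n$ this holds for all $s$, without the last term. We shall use truncations of the weights $\phi_\rho(s)=(\rho^2+s^2)^{-(n-2)/2}$, for which $\phi_\rho'\leq0$ and
\begin{equation}\label{weight}
2\phi_\rho\leq n\phi_\rho+s\phi_\rho'\leq n\phi_\rho,\qquad(n-2)\phi_\rho+s\phi_\rho'=\frac{(n-2)\rho^2}{(\rho^2+s^2)^{n/2}}.
\end{equation}

\section{Hardy and regularity estimates}\label{secloc}

\subsection{The local results}
In this section $(u,p)$ is a smooth solution of \eqref{NS} in a ball $B_8$, and $N\geq1$, $F\geq0$ are numbers such that
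\begin{equation}\label{hyp}
\|u\|^2_{L^2(B_8)}+\|p\|_{L^1(B_8)}+\|\theta_+\|_{L^m(B_8)}\leq N,\qquad\|f\|_{L^q(B_8)}\leq F.
\end{equation}
The constants $C$ may depend on $M$, $q$ and $F$. They do not depend on $N$ unless this is indicated. We shall prove two theorems.

\begin{theorem}[Hardy inequality]\label{thhardy}
Assume \eqref{hyp}. For every $\varepsilon>0$ and every $w\in H^1(B_2)$,
$$\int_{B_1}|u|^2w^2\leq C_\varepsilon N^{1+\varepsilon}\|w\|^2_{H^1(B_2)}.$$
\end{theorem}

\begin{theorem}[Regularity estimate]\label{threg}
Assume \eqref{hyp}. Then
$$\|u\|_{W^{1,m}(B_1)}+\|p\|_{L^m(B_1)}\leq C(N).$$
\end{theorem}

The second statement is a version, for curved metrics and unbounded forces, of the regularity criterion of Frehse and R\r{u}\v{z}i\v{c}ka (see \cite{FR95} and also \cite{LiYang}). We give a complete proof, by blow-up.

\subsection{Proof of Theorem \ref{thhardy}}
There are three steps. The first is the weighted estimate of \cite{FR94,Struwe95}. What matters for us is that it is linear in $N$.

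\begin{lemma}\label{lemmorrey}
Assume \eqref{hyp}. For $x\in B_6$ and $0<\rho\leq1$, with $s$ the distance to $x$,
\begin{equation}\label{morrey}
\rho^{2-n}\int_{B(x,\rho)}\big(|u|^2+|\theta|\big)+\int_{B(x,1)}s^{2-n}|\theta|\leq CN.
\end{equation}
\end{lemma}
\begin{proof}
Put $e=|u|^2+|\theta|$ and $A=\sup_{\rho\leq1}\rho^{2-n}\int_{B(x,\rho)}e$, which is finite. Let $\eta$ be a smooth cut-off function equal to $1$ on $[0,1]$ and supported in $[0,2)$. We use \eqref{virial} with $\phi=\eta\phi_\rho$. The terms containing $\eta'$ are bounded by $CN$. By \eqref{integrand} and \eqref{weight},
\begin{multline*}
\rho^{2-n}\int_{B(x,\rho)}|u|^2+\int_{B(x,1)}\phi_\rho|\theta|\\ \leq CN+C\int_{B(x,2)}\big(s^{2-n}\theta_++s^{3-n}|f|+s^{3-n}|u|+s^{4-n}e\big).
\end{multline*}
As $m>n/2$ and $q>n/3$, H\"older's inequality bounds the contribution of the first two terms of the last integral by $CN$. Next, $s^{3-n}|u|\leq s^{2-n}+s^{4-n}e$. Summing over dyadic annuli, we have for $0<\delta<1$
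$$\int_{B(x,2)}s^{4-n}e\leq C\delta^2A+C\delta^{4-n}N.$$
Since $\phi_\rho\geq c\rho^{2-n}$ on $B(x,\rho)$, we arrive at
$$\rho^{2-n}\int_{B(x,\rho)}e+\int_{B(x,1)}\phi_\rho|\theta|\leq C\delta^2A+C\delta^{4-n}N.$$
We fix $\delta$ small and take the supremum over $\rho$, which gives $A\leq CN$. Letting $\rho\to0$ then gives the bound for the second integral in \eqref{morrey}.
\end{proof}

For $V=|u|^2$, this is the hypothesis of Lemma \ref{FP} with the forbidden exponent $b=1$. To gain integrability we use the term $|\omega|^2$ in \eqref{head}. The flux $\theta u$ is cubic and is not controlled by \eqref{morrey}, so we replace $\theta_-$ by its square root. A similar device leads to the exponent $4/3$ in \cite{Constantin}.

\begin{lemma}\label{lemvort}
Every smooth solution of \eqref{NS} in a unit ball $B_1$, for one of the metrics $\rho^{-2}g$ with $0<\rho\leq1$, satisfies
\begin{multline*}
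\|\omega\|^2_{L^{4/3}(B_{3/4})}\leq C\big(1+\|\theta\|_{L^1(B_1)}\big)^{1/2}\\ \times\int_{B_1}\Big[\big(|\theta|^{1/2}+\theta_++|h|\big)(1+|u|)+|h|^2\Big].
\end{multline*}
\end{lemma}
\begin{proof}
Choose a smooth convex function $\beta$ with $\beta(t)=2-2\sqrt{1-t}$ for $t\leq0$, which is affine for $t\geq1$. Then $\beta'$ and $\beta''$ are bounded, and
$$\beta'(t)\geq(1+|t|)^{-1/2},\qquad|\beta(t)|\leq C(|t|^{1/2}+t_+).$$
Let $\eta\in C_c^\infty(B_1)$ be non-negative and equal to $1$ on $B_{3/4}$. We multiply \eqref{head} by $\eta\beta'(\theta)$ and integrate. Since $\dive u=0$,
\begin{multline*}
\int\eta\big(\beta'(\theta)|\omega|^2+\beta''(\theta)|\nabla\theta|^2\big)=\int\beta(\theta)\big(\Delta_g\eta+\nabla_u\eta\big)\\+\int\beta'(\theta)\big(\eta\,g(h,u)+\nabla_h\eta\big)+\int\eta\beta''(\theta)\nabla_h\theta.
\end{multline*}
In the last integral we use $|\nabla_h\theta|\leq|\nabla\theta|^2+|h|^2$. It follows that $\int_{B_{3/4}}(1+|\theta|)^{-1/2}|\omega|^2$ is at most a constant times the integral in the statement. We conclude by H\"older's inequality on $B_{3/4}$:
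\begin{equation*}
\|\omega\|_{L^{4/3}}^2\leq\Big(\int(1+|\theta|)\Big)^{1/2}\int(1+|\theta|)^{-1/2}|\omega|^2.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lemgain}
Assume \eqref{hyp}. For $x\in B_5$ and $0<\rho\leq1/4$,
\begin{equation}\label{gain}
\rho\Big(\rho^{-n}\int_{B(x,\rho)}|u|^{5/2}\Big)^{2/5}\leq CN^{3/4}.
\end{equation}
\end{lemma}
\begin{proof}
We rescale $B(x,4\rho)$ to a unit ball by \eqref{scaling}. In this proof, $B_t$ denotes the rescaled balls centered at $x$. By Lemma \ref{lemmorrey}, and because $m>n/2$ and $q>n/3$, the rescaled solution satisfies on $B_1$
$$\|u\|_{L^2}^2+\|\theta\|_{L^1}+\|\theta_+\|_{L^m}\leq CN,\qquad\|f\|_{L^q}\leq F.$$
As $m,q>2$, we also have $\|\theta_+\|_{L^2}\leq CN$ and $\|h\|_{L^2}\leq CN^{1/2}$. Lemma \ref{lemvort} gives $\|\omega\|^2_{L^{4/3}(B_{3/4})}\leq CN^{1/2}N^{3/2}$. By \eqref{divcurl}, $\|u\|_{W^{1,4/3}(B_{1/2})}\leq CN$.

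Let $v=\zeta u$, where $\zeta\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$, and let $v_\tau$ be the mollification of $v$ at scale $\tau$ in a chart. For all $\tau>0$,
$$\|v_\tau\|_{L^\infty}\leq C_1N^{1/2}\tau^{-1},\qquad\|v-v_\tau\|_{L^{4/3}}\leq CN\tau.$$
The first bound comes from \eqref{morrey} for small $\tau$, and from the bound for $\|v\|_{L^2}$ otherwise. Given $\lambda>0$, we take $\tau=2C_1N^{1/2}/\lambda$ and find
$$|\{|v|>\lambda\}|\leq|\{|v-v_\tau|>\lambda/2\}|\leq C(N\tau/\lambda)^{4/3}\leq C\big(N^{3/4}/\lambda\big)^{8/3}.$$
Since $5/2<8/3$, this implies $\|v\|_{L^{5/2}}\leq CN^{3/4}$, which is \eqref{gain}.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{thhardy}.}
We interpolate between \eqref{morrey} and \eqref{gain}. If $b\in(1,5/4]$ is close enough to $1$, then
$$\rho^2\Big(\rho^{-n}\int_{B(x,\rho)}|u|^{2b}\Big)^{1/b}\leq CN^{1+\varepsilon},\qquad x\in B_5,\quad\rho\leq1/4.$$
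In a chart, $V=|u|^2\mathbf 1_{B_2}$ therefore satisfies the hypothesis of Lemma \ref{FP} with $\Lambda=CN^{1+\varepsilon}$. Large radii cause no difficulty, because $V$ has bounded support and $2b\leq n$. It remains to apply that lemma to $\zeta w$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. \qed

\subsection{Proof of Theorem \ref{threg}}
We start with a Liouville property.

\begin{lemma}\label{liouville}
Let $(u,p)$ be a smooth solution of \eqref{flat} on $\R^n$ with $f=0$. Suppose that $\theta\leq0$, that $\int|x|^{2-n}|\theta|\,dx<\infty$, and that for all $x$ and $\rho$
$$\int_{B(x,\rho)}|u|^2\leq C\rho^{n-2},\qquad\int_{B(x,\rho)}|u|^{5/2}\leq C\rho^{n-5/2}.$$
Then $u=0$.
\end{lemma}
\begin{proof}
Consider the solutions $u_L(x)=Lu(Lx)$, with head pressure $\theta_L(x)=L^2\theta(Lx)$, as $L\to\infty$. They satisfy the same two bounds. For every $k>0$, dominated convergence gives
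$$\int_{|x|<k}|\theta_L|=L^{2-n}\int_{|x|<kL}|\theta|\longrightarrow0.$$
By Lemma \ref{lemvort}, the vorticity of $u_L$ tends to zero in $L^{4/3}_{loc}$. By \eqref{divcurl}, the family $(u_L)$ is bounded in $W^{1,4/3}_{loc}$. It is also bounded in $L^{5/2}_{loc}$, so it is relatively compact in $L^2_{loc}$. Any limit $U$ has zero divergence and zero vorticity, and is thus harmonic. Since $\int_{B(x,\rho)}|U|^2\leq C\rho^{n-2}$, the mean value property gives $U=0$. We have shown that
\begin{equation}\label{tail}
L^{2-n}\int_{|x|<2L}\big(|u|^2+|\theta|\big)\longrightarrow0.
\end{equation}

We now use \eqref{virial} at the origin with $\phi(s)=\eta(s/L)\phi_1(s)$, where $\eta$ is as in Lemma \ref{lemmorrey}. The terms containing $\eta'$ tend to zero by \eqref{tail}. The three remaining terms in \eqref{integrand} are non-positive, by \eqref{weight} and $\theta\leq0$. Hence $\int(1+|x|^2)^{-n/2}|u|^2=0$.
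\end{proof}

\noindent{\bf End of the proof of Theorem \ref{threg}.}
For $x\in\overline{B_4}$, let $\varrho(x)$ be the largest $\rho\leq1$ such that
$$\rho^{2m-n}\int_{B(x,\rho)}|u|^{2m}\leq1.$$
As $2m>n$, the function $\varrho$ is positive and $1$-Lipschitz. It is enough to bound
$$D=\max_{x\in\overline{B_4}}\frac{4-d(x_0,x)}{\varrho(x)}$$
in terms of $N$. Indeed, this bounds $\|u\|_{L^{2m}(B_2)}$, and \eqref{stokes} applies with $T=u\otimes u$.

Suppose that $D_j\to\infty$ for a sequence of solutions satisfying \eqref{hyp} with the same $N$ and $F$. Let $x_j$ be a point where the maximum is attained, and let $\rho_j=\varrho_j(x_j)$. Then $\rho_j\to0$, and $\varrho_j\geq\rho_j/2$ on $B(x_j,D_j\rho_j/2)$. We rescale by \eqref{scaling} with $\rho=\rho_j$ and denote the new solutions by $(u_j,p_j)$. In suitable charts centered at $x_j$, the metrics converge to the Euclidean one in $C^2_{loc}(\R^n)$.

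The fields $u_j$ are bounded in $L^{2m}_{loc}$, and they have norm $1$ in $L^{2m}$ of the unit ball. The pressures are bounded in $L^1_{loc}$ by \eqref{morrey}. Furthermore
$$\|f_j\|_{L^q}\leq\rho_j^{3-n/q}F\to0,\qquad\|(\theta_j)_+\|_{L^m}\leq\rho_j^{2-n/m}N\to0.$$
By \eqref{stokes}, along a subsequence, $u_j\to u$ weakly in $W^{1,m}_{loc}$ and strongly in $L^{2m}_{loc}$, while $p_j\to p$ weakly in $L^m_{loc}$. The limit solves \eqref{flat} on $\R^n$ with $f=0$, and it is smooth by the bootstrap. It satisfies $u\neq0$ and $\theta\leq0$. The estimates \eqref{morrey} and \eqref{gain} are scale invariant and pass to the limit by lower semicontinuity. They provide the other hypotheses of Lemma \ref{liouville}, and we reach a contradiction. \qed

\section{Existence theorems}\label{secex}

\subsection{Regular solutions of finite energy}

\begin{theorem}[Existence in every dimension]\label{main}
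Let $n\geq5$, and let $M$ satisfy {\bf (E)}, {\bf (C)} or {\bf (N)}. Let
$$f\in L^{2n/(n+2)}\cap L^q,\qquad\max(2,n/3)<q<\infty.$$
In the case {\bf (C)}, assume that $f$ is orthogonal to the Killing fields. Then \eqref{NS} has a solution with
$$u\in\mathcal V\cap W^{2,q}_{loc},\qquad p\in W^{1,q}_{loc},\qquad a(u,u)\leq\int_Mg(f,u).$$
This solution is smooth on every open set where $f$ is smooth, and $u$ is bounded if $q>n/2$.
\end{theorem}

The orthogonality condition is necessary, as one sees by testing \eqref{NS} with a Killing field. On $\mathbb{T}^n$ it says that $f$ has mean zero.

Until the last step of the proof, we assume \eqref{qm} and take $f$ smooth with compact support. We first write \eqref{NS} as an equation in the separable Banach space
$$X=\mathcal V\cap L^{2m}.$$
Note that $X\subset L^4$, since $2^*<4<2m$.

Let $T\in L^2\cap L^m$ be a symmetric $2$-tensor. There is a unique pair $(v,p)\in\mathcal V\times L^2$, with $p$ of mean zero in the case {\bf (C)}, such that
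\begin{equation}\label{weak}
a(v,Y)-\int_Mp\dive Y=\int_Mg(f,Y)+g(T,\nabla Y)\qquad\text{for all }Y\in\mathcal E.
\end{equation}
Indeed, the Lax-Milgram theorem gives $v$ such that \eqref{weak} holds for $Y\in\mathcal V$. In the case {\bf (C)} both sides vanish on Killing fields. The identity thus holds for all divergence free $Y$, and $p$ is determined by taking $Y=Y_\varphi$. This is the choice of pressure made in \cite{Pierfelice}. Raising \eqref{stokes} to the power $2m$ and summing over a cover by unit balls, we see that $v\in X$ and that $v$ depends continuously on $T$.

Let $v_f$ be the solution for $T=0$. Let $Q(u_1,u_2)$ be the solution with zero force and $T=\frac12(u_1\otimes u_2+u_2\otimes u_1)$. Then $Q$ is a bounded bilinear map from $X\times X$ to $X$, and we have to solve
\begin{equation}\label{fixed}
u=v_f+Q(u,u).
\end{equation}
By \eqref{stokes} and the bootstrap, a solution $u\in X$ of \eqref{fixed} and its pressure $p\in L^2$ are smooth, solve \eqref{NS}, and tend to zero at infinity.

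\begin{prop}[A priori estimate]\label{apriori}
Let $u\in X$ solve \eqref{fixed}, and suppose that $\|f\|_{L^{2n/(n+2)}}+\|f\|_{L^q}\leq F$. Then
\begin{equation}\label{energy}
a(u,u)=\int_Mg(f,u),
\end{equation}
and for every unit ball $B_1$,
$$\|u\|_{\mathcal E}+\|u\|_{W^{1,m}(B_1)}+\|p\|_{L^m(B_1)}\leq C(M,q,F).$$
\end{prop}
\begin{proof}
\emph{Step 1: energy and pressure.} We take $Y=u$ in \eqref{weak}. The term $\int g(u\otimes u,\nabla u)=\frac12\int\nabla_u|u|^2$ vanishes. Indeed, inserting a cut-off function $\chi_L$ at distance $L$ produces an error at most $\|u\|^2_{L^4}\||u|\nabla\chi_L\|_{L^2}$, which tends to zero. This proves \eqref{energy}, and $\|u\|_{\mathcal E}\leq C$ follows from Remark \ref{rem}.

Next we take $Y=Y_\varphi$. By \eqref{Yphi} and $\|u\otimes u\|_{L^{n/(n-2)}}\leq C$,
$$\Big|\int_Mp\,\varphi\Big|\leq C\big(\|\varphi\|_{L^2}+\|\varphi\|_{L^{n/2}}\big).$$
In the case {\bf (C)} this extends to all $\varphi$, because $p$ has mean zero. Hence, for every set $G$ of finite measure,
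\begin{equation}\label{sets}
\int_G\big(|u|^2+|p|\big)\leq C\big(|G|^{1/2}+|G|^{2/n}\big).
\end{equation}
The function $z=(\theta-1)_+$ has compact support. For $G=\{\theta>1\}$, the left side of \eqref{sets} is at least $|G|$. Thus $|G|\leq C$ and $\|z\|_{L^1}\leq C$. By \eqref{sets} again, \eqref{hyp} holds on every ball of radius $8$ with
\begin{equation}\label{defN}
N=C\big(1+\|z\|_{L^m}\big).
\end{equation}
In view of Theorem \ref{threg}, it remains to bound $N$.

\emph{Step 2: the scalar estimate.} Put
$$\sigma=\frac{n-2}{n}\,m,\qquad w=z^{\sigma/2},\qquad W=\|w\|_{H^1}.$$
The condition $q>2$ means that $\sigma>2$. The Sobolev inequality gives $\|z\|_{L^m}=\|w\|_{L^{2^*}}^{2/\sigma}\leq CW^{2/\sigma}$. We multiply \eqref{head} by $z^{\sigma-1}=w^{2-2/\sigma}$ and integrate. The transport term disappears and the vorticity term has the good sign, so that
\begin{equation}\label{scalar}
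\|\nabla w\|^2_{L^2}\leq C\,\big\|h\,w^{1-2/\sigma}\big\|_{L^2}\big(\|uw\|_{L^2}+\|\nabla w\|_{L^2}\big).
\end{equation}
We apply Theorem \ref{thhardy} with $\varepsilon=1/\sigma$ and sum over a cover of $M$. This gives
$$\|uw\|_{L^2}\leq CN^\gamma W,\qquad\gamma=\tfrac12\big(1+\tfrac1\sigma\big).$$
Since $\frac1q+\big(1-\frac2\sigma\big)\frac1{2^*}=\frac12$, H\"older's inequality yields
$$\big\|f\,w^{1-2/\sigma}\big\|_{L^2}\leq\|f\|_{L^q}\|w\|_{L^{2^*}}^{1-2/\sigma}\leq CW^{1-2/\sigma}.$$
The curvature term in $h$ is absent in the case {\bf (E)}. In the other two cases $\|u\|_{L^2}\leq C$, and
$$\big\|r(u)\,w^{1-2/\sigma}\big\|_{L^2}\leq C\|u\|_{L^2}^{2/\sigma}\|uw\|_{L^2}^{1-2/\sigma}\leq C(N^\gamma W)^{1-2/\sigma}.$$
Inserting these bounds in \eqref{scalar}, we obtain
$$\|\nabla w\|^2_{L^2}\leq C(N^\gamma W)^{2-2/\sigma}=CN^{1-1/\sigma^2}W^{2-2/\sigma}.$$

\emph{Step 3: conclusion.} As $1<\sigma<m$ and $\|z\|_{L^1}\leq C$, interpolation and Young's inequality give $\|w\|^2_{L^2}=\|z\|^\sigma_{L^\sigma}\leq\frac12W^2+C$. Therefore $W^2\leq C+CN^{1-1/\sigma^2}W^{2-2/\sigma}$, and
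$$\|z\|_{L^m}\leq CW^{2/\sigma}\leq CN^{1-1/\sigma^2}.$$
By \eqref{defN}, $N\leq CN^{1-1/\sigma^2}$. Hence $N\leq C$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
The map $Q$ need not be compact when $M$ is not. We therefore use the continuation argument of Smale \cite{Smale}. Consider the smooth map
$$H(u,t)=u-Q(u,u)-tv_f,\qquad(u,t)\in X\times[0,1].$$

We claim that $H(\cdot,t)$ is Fredholm of index zero. The space $X$ is compactly embedded in $L^m_{loc}$, and a given $u\in X$ is a limit in $L^4\cap L^{2m}$ of bounded fields with compact support. Hence $v\mapsto u\otimes v$ is compact from $X$ to $L^2\cap L^m$. So $Q(u,\cdot)$ is compact on $X$, which proves the claim.

Next, $\Sigma=H^{-1}(0)$ is compact. Let $(u_j,t_j)\in\Sigma$. By Proposition \ref{apriori}, applied to the forces $t_jf$, and by the bootstrap, $(u_j)$ is bounded in $\mathcal V\cap L^\infty$. Along a subsequence, $t_j\to t$, and $u_j\to u$ weakly in $\mathcal V$ and strongly in $L^2_{loc}$. Then $u\in X$ and $u_j\otimes u_j\to u\otimes u$ weakly in $L^2$, so that $(u,t)\in\Sigma$. By \eqref{energy},
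$$a(u_j,u_j)=t_j\int_Mg(f,u_j)\longrightarrow t\int_Mg(f,u)=a(u,u).$$
The convergence is thus strong in $\mathcal V$. By the $L^\infty$ bound it is strong in $X$.

Suppose now that $\Sigma$ does not meet $\{t=1\}$. Fredholm maps are locally proper \cite{Smale}. So $\Sigma$ has an open neighborhood $O$ in $X\times[0,1]$ such that $\overline O$ does not meet $\{t=1\}$ and $H$ is proper on $\overline O$. By \eqref{energy}, the only zero of $H(\cdot,0)$ is $u=0$, and the differential there is the identity. Consequently, for all small $y\in X$, the set $H^{-1}(y)\cap\overline O$ is compact, is contained in $O$, and has exactly one point in $\{t=0\}$. By the Sard-Smale theorem, we can choose such a $y$ which is a regular value of both $H$ and $H(\cdot,0)$. We obtain a compact one-dimensional manifold with exactly one boundary point, which is impossible. Hence \eqref{fixed} has a solution.

Finally, let $f$ be as in the theorem, with $q<n$. We approximate it in $L^{2n/(n+2)}\cap L^q$ by smooth compactly supported fields, orthogonal to the Killing fields in the case {\bf (C)}. The bounds of Proposition \ref{apriori} are uniform along the corresponding solutions. A subsequence converges weakly to a solution of \eqref{NS} which satisfies the same bounds and the energy inequality. The bootstrap bounds $(u,p)$ in $W^{2,q}\times W^{1,q}$ on unit balls, uniformly, and all the assertions follow. If $q\geq n$, we first use a smaller exponent satisfying \eqref{qm}, and then apply the bootstrap with the given one. \qed

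\subsection{Self-similar solutions}
The local theory also applies to scale invariant forces, which are not covered by Theorem \ref{main}. Let $S$ be the unit sphere of $\R^n$.

\begin{theorem}[Self-similar solutions]\label{thss}
Let $n\geq6$ and $n/3<q<\infty$. Let $f$ be homogeneous of degree $-3$ on $\R^n\setminus\{0\}$, with $f|_S\in L^q(S)$. Then \eqref{flat} has a solution in $\R^n\setminus\{0\}$ such that $u\in W^{2,q}_{loc}$ and $p\in W^{1,q}_{loc}$ are homogeneous of degrees $-1$ and $-2$. It is smooth on every open set where $f$ is smooth.
\end{theorem}
\begin{proof}
In this proof we set $\sigma=(n-2)/2\geq2$. Since $\sigma\frac{n-1}{n-3}>\frac n2$, and in view of the bootstrap, we may decrease $q$ so that \eqref{qm} holds and $m\leq\sigma\frac{n-1}{n-3}$. Integrals and norms are taken on $S$, while derivatives are those of $\R^n$. A vector field $Y$ which is homogeneous of degree $-k$ satisfies
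\begin{equation}\label{sphere}
\int\dive Y=(n-1-k)\int x\cdot Y.
\end{equation}
We first estimate a smooth homogeneous solution, with constants depending only on $n$, $q$ and a bound for $\|f\|_{L^q}$. Put $Z=1+\|\theta_+\|_{L^m}$.

\emph{Step 1: the energy.} As in \cite{Sverak,BGLWX}, we use the function $\psi=x\cdot u$. Since $x\cdot\nabla p=-2p$, it solves
$$-\Delta\psi+u\cdot\nabla\psi=2\theta+x\cdot f.$$
Integrating this equation against $1$ and against $\psi_+$, we get from \eqref{sphere}
\begin{equation}\label{psi}
(n-2)\int\psi^2=\int(2\theta+x\cdot f),\qquad\int(2\theta+x\cdot f)\psi_+\geq0.
\end{equation}
Indeed, the last integral equals $\int|\nabla\psi_+|^2+\frac{n-2}2\int\psi_+^3$. The first relation gives $\int\psi^2+\int|\theta|\leq CZ$. The second one then gives
$$-\int\theta\psi\leq\tfrac12\int|f|\psi_++\int\theta_+\psi_-\leq CZ^{3/2}.$$
On the other hand, \eqref{locen} and \eqref{sphere} yield
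\begin{equation}\label{ensphere}
\int|\nabla u|^2+(n-4)\int|u|^2=\int f\cdot u-(n-4)\int\theta\psi.
\end{equation}
Hence $\int(|u|^2+|p|)\leq CZ^{3/2}$. By homogeneity, \eqref{hyp} holds with $N=CZ^{3/2}$ on the balls $B(x_0,8)$ with $|x_0|=20$.

\emph{Step 2: the scalar estimate.} We multiply \eqref{head} by $\theta_+^{\sigma-1}$. The fields $\theta_+^{\sigma-1}\nabla\theta$, $\theta_+^\sigma u$ and $\theta_+^{\sigma-1}f$ are homogeneous of degree $1-n$, so their divergences have integral zero on $S$. Thus \eqref{scalar} holds on $S$, with $h=f$ and $w=\theta_+^{\sigma/2}$. As $x\cdot\nabla w=-\sigma w$, the quantity $W=\|\nabla w\|_{L^2}$ is equivalent to the norm of $w$ in $H^1(S)$. By the H\"older and Sobolev inequalities,
$$\big\|fw^{1-2/\sigma}\big\|_{L^2}\leq C\|f\|_{L^{n/3}}W^{1-2/\sigma},\qquad\|\theta_+\|_{L^m}\leq CW^{2/\sigma}.$$
Theorem \ref{thhardy} with $\varepsilon=1/6$ gives $\|uw\|_{L^2}\leq CN^{7/12}W\leq CZ^{7/8}W$. We deduce that $W^{2/\sigma}\leq CZ^{7/8}$, and hence that $Z\leq C$. By Theorem \ref{threg}, $(u,p)$ is bounded in $W^{1,m}_{loc}\times L^m_{loc}$ away from the origin.

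\emph{Step 3: existence.} Assume first that $f$ is smooth on $S$. Let $\Gamma$ be the fundamental tensor of the Stokes system, which is homogeneous of degree $2-n$. Consider the maps
$$u\longmapsto\Gamma*\big(tf-(u\cdot\nabla)u\big),\qquad0\leq t\leq1,$$
on the Banach space of divergence free $C^1$ fields on $\R^n\setminus\{0\}$ which are homogeneous of degree $-1$. The convolution converges because $n>3$, and the associated pressure is homogeneous of degree $-2$. By interior regularity these maps form a compact homotopy. Their fixed points are smooth, and they are bounded in $C^1$ near $S$ by Step 2 and the bootstrap.

For $t=0$, \eqref{scalar} gives $\theta\leq0$, then \eqref{psi} gives $\psi=0$, and \eqref{ensphere} gives $u=0$. This fixed point has index one, since the map is quadratic. The Leray-Schauder degree therefore provides a fixed point for $t=1$. A general $f$ is obtained by approximation in $L^q(S)$, using the bounds of Step 2 and the bootstrap.
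\end{proof}

\section{Remarks on the remaining questions}\label{secrem}

Theorem \ref{main} produces one regular solution. It does not say that every weak solution of finite energy is regular. For such a solution, we do not know how to justify the multiplication of \eqref{head} by a nonlinear function of $\theta$.

Our argument also leaves aside domains with the no-slip condition. The results of Section \ref{secloc} hold in the interior of any domain. However, $\theta=p$ on the boundary, and \eqref{scalar} acquires a boundary term which we cannot control.

Finally, we do not reach the critical exponent $q=n/3$. In that case $m=n/2$, and the integral of $s^{2-n}\theta_+$ in Lemma \ref{lemmorrey} is no longer bounded by $\|\theta_+\|_{L^m}$. In dimension $5$ the range $5/3<q\leq2$ is not covered either.

\end{document}
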